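\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\conj}[2]{{}^{#1}#2}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\AComm}{AComm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}

\title{Factorizations of commensurations and the normal subgroups\\
of the commensurator of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

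\begin{document}
\maketitle

\begin{abstract}
We determine which commensurations of a free group or of a surface group are
products of automorphisms of finite index subgroups. The only obstruction is a
count of composition factors. When it vanishes two automorphisms suffice, and
one of them can be taken to be an involution. As a consequence we find all
normal subgroups of the abstract commensurator of a non-abelian free group of
finite rank: its commutator subgroup is simple, and its abelianization is free
abelian with a basis indexed by the non-abelian finite simple groups.
\end{abstract}

\section{Introduction}

A group can have symmetries which become visible only after passing to subgroups
of finite index. They form its \textbf{abstract commensurator} $\Comm(\Gamma)$.
An element of this group, called a commensuration, is an isomorphism between two
finite index subgroups of $\Gamma$, where two isomorphisms are identified if they
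agree on a finite index subgroup. For instance
$\Comm(\Z^n)=\mathrm{GL}_n(\Q)$, whose normal subgroups are accounted for by the
scalars and the determinant.

Throughout the paper, $\Gamma$ is either a non-abelian free group of finite rank
or the fundamental group of a closed orientable surface of genus at least $2$. In
the first case we also write $F$ for $\Gamma$. The group $\Comm(F)$ does not
depend on the rank of $F$, and it is not finitely generated \cite{BB}. In the
second case $\Comm(\Gamma)$ plays the role of a mapping class group for the
universal hyperbolic solenoid (cf.\ \cite{BNS}, \cite{Odden}). The most evident
commensurations are the automorphisms of finite index subgroups. Following
\cite{BELRVW}, we write $\AComm(\Gamma)$ for the subgroup that they generate.

Lubotzky asked whether $\Comm(F)$ is simple \cite[Problem 20.7.2]{CM}, and a
similar question for commensurators of tree lattices goes back to \cite{LMZ}.
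Caprace proved that $\Comm(F)$ has a smallest non-trivial normal subgroup, and
that this subgroup is simple \cite[Theorem A.2]{Cap}. Barnea, Ershov, Le Boudec,
Reid, Vannacci and Weigel identified it with $\AComm(F)$ and showed that it has
infinite index \cite[Theorem A]{BELRVW}. Le Boudec \cite{LB} then constructed
free abelian quotients of commensurators, and proved that the commensurator of a
cocompact lattice in the automorphism group of a regular tree is not virtually
simple either.

These results reduce the description of the normal subgroups of $\Comm(F)$ to the
determination of the group $\Comm(F)/\AComm(F)$, and they bound this group from
below. As far as we know, it has remained open whether it is abelian. An upper
bound requires a method for writing a given commensuration as a product of
automorphisms. The aim of this article is to give such a method, with the least
possible number of factors.

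Let $\cZ$ be the free abelian group on the isomorphism classes of finite simple
groups. For a finite group $G$, let $[G]\in\cZ$ be the sum of its composition
factors, with multiplicity. Suppose that $g\in\Comm(\Gamma)$ is represented by an
isomorphism $U\to U'$. Let $G$ and $G'$ be the permutation groups induced by
$\Gamma$ on $\Gamma/U$ and $\Gamma/U'$, with point stabilizers $H$ and $H'$. Then
\begin{equation}\label{eq:delta}
\delta(g):=\big([G']-[H']\big)-\big([G]-[H]\big)
\end{equation}
defines a homomorphism $\delta\colon\Comm(\Gamma)\to\cZ$. We prove the following
results.

\begin{thm}[Theorem \ref{thm:factor} below]\label{thm:A}
For $g\in\Comm(\Gamma)$ the following are equivalent.
\begin{enumerate}
\item $\delta(g)=0$.
\item $g\in\AComm(\Gamma)$.
\item $g=\alpha\beta$, where $\alpha$ and $\beta$ are automorphisms of finite
index subgroups of $\Gamma$ and $\alpha$ has order $2$.
\end{enumerate}
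\end{thm}

\begin{thm}[Theorem \ref{thm:normal} below]\label{thm:B}
Let $F$ be a non-abelian free group of finite rank.
\begin{enumerate}
\item The commutator subgroup of $\Comm(F)$ is equal to $\ker\delta=\AComm(F)$.
In particular it is simple.
\item The abelianization of $\Comm(F)$ is free abelian, with a basis indexed by
the non-abelian finite simple groups.
\item The non-trivial normal subgroups of $\Comm(F)$ are exactly the preimages
under $\delta$ of the subgroups of $\delta(\Comm(F))$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:A}, a product of any number of automorphisms of finite index
subgroups can be rewritten as a product of two. One factor is not enough
(Example \ref{ex:sharp}). Theorem \ref{thm:B} has the following consequence.

\begin{cor}\label{cor:intro}
The proper quotients of $\Comm(F)$ are exactly the countable abelian groups.
Every finite dimensional representation of $\Comm(F)$, over any field, has
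abelian image.
\end{cor}

In \S\ref{sec:delta} we construct $\delta$ and compute its image. This is included
to keep the paper self-contained. We claim no novelty for $\delta$ or for the
existence of free abelian quotients, for which see \cite{BELRVW} and \cite{LB}.
The new part is the implication $(1)\Rightarrow(3)$, proved in \S\ref{sec:kernel}.
Given $g$ with $\delta(g)=0$, we construct a subgroup $V$ such that $V$ and
$gVg^{-1}$ are placed symmetrically in the group they generate, and then we
exchange them by an involution. The last section deduces Theorem \ref{thm:B} and
discusses some further consequences.

\section{The commensurability class of $\Gamma$ and its composition factors}
\label{sec:delta}

\subsection{The class $\cL$}\label{sub:class}

Finite index subgroups of $\Gamma$ have trivial centralizer in $\Gamma$, so inner
automorphisms embed $\Gamma$ in $\Comm(\Gamma)$. If $g$ is represented by
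$\varphi\colon U\to U'$, then $gug^{-1}=\varphi(u)$ for all $u\in U$. In
particular,
\begin{equation}\label{eq:centralizer}
\text{an element of $\Comm(\Gamma)$ which centralizes a finite index subgroup of
$\Gamma$ is trivial.}
\end{equation}
We write $\conj{g}{U}:=gUg^{-1}$. Let $\cL$ be the set of finite index subgroups
of conjugates of $\Gamma$ in $\Comm(\Gamma)$. It is closed under conjugation and
finite intersections, and any two of its members are commensurable.

For $W\in\cL$, the above remarks identify $\Aut(W)$ with the normalizer of $W$ in
$\Comm(\Gamma)$. Since $W$ is finitely generated, $W\cap\Gamma$ contains a
characteristic finite index subgroup of $W$. Hence every element of $\Aut(W)$ is
also an automorphism of a finite index subgroup of $\Gamma$. An element $g$ of
finite order is such an automorphism too, as it normalizes
$\bigcap_i\conj{g^i}{\Gamma}$.

The Euler characteristic $\chi$ is non-zero on $\cL$, and $\chi(U)=[W:U]\chi(W)$
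for $U\le W$. Therefore
\begin{equation}\label{eq:index}
[U:U\cap\conj{g}{U}]=[\conj{g}{U}:U\cap\conj{g}{U}]
\qquad\text{for all } U\in\cL \text{ and } g\in\Comm(\Gamma).
\end{equation}

\subsection{The homomorphism $\delta$}

Let $K$ be a subnormal subgroup of finite index in $U\in\cL$. Refine a subnormal
series from $K$ to $U$ so that all its quotients are simple, and let
$c(U,K)\in\cZ$ be the sum of these quotients. If $K_0$ is the normal core of $K$
in $U$, then $c(U,K)=[U/K_0]-[K/K_0]$ by the Jordan--H\"older theorem, so $c(U,K)$
does not depend on the series. If $K'$ is subnormal of finite index in $K$, then
$c(U,K')=c(U,K)+c(K,K')$.

\begin{lemma}\label{lem:cocycle}
Any two groups $U,U'\in\cL$ have a common subnormal subgroup $K$ of finite index.
The element $\delta(U,U'):=c(U,K)-c(U',K)$ does not depend on $K$, and
\[
\delta(U,U'')=\delta(U,U')+\delta(U',U''),\qquad
\delta(\conj{g}{U},\conj{g}{U'})=\delta(U,U').
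\]
\end{lemma}

\begin{proof}
Let $K_1$ and $K_2$ be the normal cores of $U\cap U'$ in $U$ and in $U'$. Each of
them normalizes the other, so $K_1\cap K_2$ is normal in both. Hence it is
subnormal in $U$ and in $U'$.

If $K$ and $K'$ are subnormal subgroups of the same group, then $K\cap K'$ is
subnormal in $K$ and in $K'$. Together with the additivity of $c$, this shows that
$\delta(U,U')$ is well defined. It also shows that $U,U',U''$ have a common
subnormal subgroup of finite index, which gives the first identity. The second
one is clear.
\end{proof}

For $g\in\Comm(\Gamma)$ we put $\delta(g):=\delta(U,\conj{g}{U})$. By Lemma
\ref{lem:cocycle} this does not depend on $U\in\cL$, and
\[
\delta(gh)=\delta(U,\conj{g}{U})+\delta(\conj{g}{U},\conj{gh}{U})
=\delta(g)+\delta(h).
\]
If $g$ is represented by an isomorphism $U\to U'$ between subgroups of $\Gamma$,
then $\delta(g)=\delta(\Gamma,U')-\delta(\Gamma,U)$. Computing the two terms with
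the normal cores of $U'$ and $U$ in $\Gamma$ gives \eqref{eq:delta}. Since
$\delta$ vanishes on the normalizer of each member of $\cL$, we have
\begin{equation}\label{eq:easy}
\AComm(\Gamma)\le\ker\delta .
\end{equation}

\subsection{The image of $\delta$}

Let $\cZ_0$ be the kernel of the homomorphism $\cZ\to\Q^\times$ which sends $[G]$
to $|G|$. It is free abelian on the elements
\[
\varepsilon_S:=[S]-[\Z/|S|\Z],\qquad S\text{ a non-abelian finite simple group}.
\]

\begin{lemma}\label{lem:image}
The image of $\delta$ is $\cZ_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:index} the image is contained in $\cZ_0$. Given $S$, choose a finite
index subgroup $W\le\Gamma$ which maps onto a free group of rank $|S|$. Then $W$
has normal subgroups $U$ and $U'$ with $W/U\cong\Z/|S|\Z$ and $W/U'\cong S$. They
have the same Euler characteristic, so they are isomorphic. If $g$ is represented
by an isomorphism $U\to U'$, then
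$\delta(g)=\delta(W,U')-\delta(W,U)=\varepsilon_S$.
\end{proof}

\section{Exact kernel of $\delta$}\label{sec:kernel}

In this section we prove Theorem \ref{thm:A}. There are three preparatory steps.
First we show that a pair of finite groups with the same composition factors
becomes symmetric after multiplication by a suitable ``triangle''. Next we find
finite quotients whose translates under a given commensuration are independent,
which will let us insert this triangle. Then we lift symmetries of finite
quotients to involutions.

\subsection{Pairs of finite groups}

By a \textbf{pair} we mean an ordered pair $(A,B)$ of subgroups of some finite
group. Its \textbf{ambient group} is $\langle A,B\rangle$. An isomorphism
$(A,B)\to(A',B')$ is an isomorphism of the ambient groups which sends $A$ to $A'$
and $B$ to $B'$. The \textbf{reduction} of $(A,B)$ is the pair $(A/N,B/N)$, where
$N$ is the normal core of $A\cap B$ in $\langle A,B\rangle$. We put
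\[
(A,B)\times(A',B'):=(A\times A',B\times B'),\qquad (A,B)^*:=(B,A).
\]
The formation of ambient groups and of reductions commutes with products. So the
isomorphism classes of reductions form a commutative monoid $\cM$, and every pair
defines an element of $\cM$. The pairs $(A,A)$ define the identity element.

We call a pair \textbf{symmetric} if the ambient group of its reduction has an
automorphism $\theta$ with $\theta^2=\mathrm{id}$ which exchanges the two
subgroups. A product of symmetric pairs is symmetric. For any pair $P$, the pair
$P\times P^*$ is symmetric, as one sees by exchanging the two coordinates.

For three subgroups $A,B,C$ of a finite group, we define the \textbf{triangle}
\[
\Delta(A,B,C):=(A,B)\times(B,C)\times(C,A).
\]

\begin{lemma}\label{lem:triangle}
Let $P=(X,Y)$ be a pair with $[X]=[Y]$. Then there are subgroups $A,B,C$ of a
finite group such that $P\times\Delta(A,B,C)$ is symmetric.
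\end{lemma}

\begin{proof}
In $\cM$ we have
\[
\Delta(A,B,C)\times\Delta(A',B',C')=\Delta(A\times A',B\times B',C\times C'),
\qquad \Delta(A,B,C)^*=\Delta(A,C,B).
\]
So the triangles form a submonoid $\cD$ of $\cM$ which is stable under $*$. Call
$P_1,P_2\in\cM$ equivalent if $P_1\times D_1=P_2\times D_2$ for some
$D_1,D_2\in\cD$. This is an equivalence relation compatible with products. Denote
by $e(A,B)$ the class of $(A,B)$ in the quotient monoid. For any three subgroups
of a finite group,
\[
e(A,A)=1,\qquad e(A,B)\,e(B,C)\,e(C,A)=1 .
\]
Taking $C=B$, we see that $e(A,B)$ is invertible with inverse $e(B,A)$. Hence
$e(A,C)=e(A,B)\,e(B,C)$.

The element $e(A,1)$ depends only on the isomorphism class of $A$. If $N$ is normal
in $A$, then the reduction of $(A,N)$ is $(A/N,1)$, and so
$e(A,1)=e(A/N,1)\,e(N,1)$. It follows that $e(A,1)$ depends only on $[A]$.
Therefore
\[
e(X,Y)=e(X,1)\,e(Y,1)^{-1}=1 .
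\]
This means that $P\times D_1=D_2$ in $\cM$ for some $D_1,D_2\in\cD$. Now
$D_1\times D_2^*$ is a triangle, and $P\times D_1\times D_2^*=D_2\times D_2^*$ is
symmetric.
\end{proof}

\subsection{Independent translates of a finite quotient}

An isomorphism between finite index subgroups is a quasi-isometry. Hence
$\Comm(\Gamma)$ acts by homeomorphisms on the Gromov boundary $\partial\Gamma$,
which is a Cantor set or a circle. We use the following standard facts.
\begin{itemize}
\item A non-trivial $u\in\Gamma$ has exactly two fixed points $u^+,u^-$, and
$u^k\xi\to u^+$ as $k\to+\infty$ for all $\xi\ne u^-$.
\item As $u$ runs over the non-trivial elements of a finite index subgroup, the
pairs $(u^+,u^-)$ are dense in $\partial\Gamma\times\partial\Gamma$.
\item If finitely many non-trivial elements of $\Gamma$ have pairwise disjoint
fixed point sets, then their $k$-th powers freely generate a free group for all
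large $k$.
\end{itemize}

\begin{lemma}\label{lem:free}
Let $g\in\Comm(\Gamma)$ have infinite order. There are $x,y\in\Gamma$ such that
the $22$ elements $g^jxg^{-j}$ and $g^jyg^{-j}$ with $|j|\le5$ lie in $\Gamma$ and
freely generate a free group.
\end{lemma}

\begin{proof}
We first show that an element $h\in\Comm(\Gamma)$ which fixes a non-empty open set
$O\subseteq\partial\Gamma$ pointwise is trivial. Put $U=\Gamma\cap h^{-1}\Gamma h$.
For $u\in U$, the element $huh^{-1}u^{-1}$ lies in $\Gamma$ and fixes $O\cap uO$
pointwise. Non-empty open sets are infinite, so $h$ commutes with $u$ whenever
$O\cap uO\neq\emptyset$. Choose a non-trivial $v\in U$ with $v^+\in O$. Then $h$
commutes with $v$. Given any $u\in U$, choose $\xi\in O$ with $u\xi\ne v^-$. For
large $k$ we have $v^ku\xi\in O$, so $h$ commutes with $v^ku$, and hence with $u$.
By \eqref{eq:centralizer} we get $h=1$.

Thus the fixed point sets of $g,g^2,\ldots,g^{10}$ are closed and nowhere dense.
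A point outside their union has an open neighbourhood $O$ such that the sets
$g^jO$ with $|j|\le5$ are pairwise disjoint. Choose non-trivial elements
$x,y\in\bigcap_{|j|\le5}g^{-j}\Gamma g^{j}$ whose four fixed points are distinct
and lie in $O$. The $22$ conjugates then have pairwise disjoint fixed point sets,
and it remains to replace $x$ and $y$ by high powers.
\end{proof}

The next result is due to M.~Hall \cite{Hall} for free groups. For surface groups
it follows from the work of Scott \cite{Scott}. Both cases are contained in
Wilton's theorem on limit groups \cite{Wilton}.

\begin{thm}[Hall, Scott]\label{thm:retract}
Every finitely generated subgroup of $\Gamma$ is a retract of a finite index
subgroup of $\Gamma$.
\end{thm}

For a fixed $g\in\Comm(\Gamma)$, a group $\Lambda\in\cL$ and a homomorphism
$\rho\colon\Lambda\to S$, we use the notations
\[
\Lambda_{[a,b]}:=\bigcap_{a\le i\le b}\conj{g^i}{\Lambda},\qquad
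\rho_i\colon\conj{g^i}{\Lambda}\to S,\quad \rho_i(u):=\rho(g^{-i}ug^{i}).
\]
Observe that
\begin{equation}\label{eq:shift}
\conj{g}{\Lambda_{[a,b]}}=\Lambda_{[a+1,b+1]},\qquad
\rho_{i+1}(gug^{-1})=\rho_i(u).
\end{equation}

\begin{prop}\label{prop:independent}
Let $g\in\Comm(\Gamma)$ have infinite order. There is a finite index subgroup
$\Lambda\le\Gamma$ with the following property. For every $2$-generated finite
group $S$ there is a homomorphism $\rho\colon\Lambda\to S$ such that
\[
\Phi:=(\rho_1,\ldots,\rho_6)\colon\Lambda_{[1,6]}\longrightarrow S^6
\]
is surjective.
\end{prop}

\begin{proof}
Take $x,y$ from Lemma \ref{lem:free}, and write $x_j=g^jxg^{-j}$ and
$y_j=g^jyg^{-j}$ for $j\in\Z$. Let $R$ be the free group generated by the $x_j$
and $y_j$ with $|j|\le5$. By Theorem \ref{thm:retract}, some finite index subgroup
$\Lambda\le\Gamma$ contains $R$ and retracts onto it.

Let $S=\langle s,t\rangle$. Define $\rho$ as the retraction followed by the
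homomorphism $R\to S$ which sends $x_0$ to $s$, $y_0$ to $t$, and the other $20$
generators to $1$. For $1\le i,j\le6$ we have $g^{-i}x_jg^i=x_{j-i}\in R$. Hence
$x_j\in\Lambda_{[1,6]}$, and $\Phi(x_j)$ has $s$ in the $j$-th coordinate and $1$
in the others. The same holds for $y_j$ and $t$. These twelve images generate
$S^6$.
\end{proof}

It will be important that $\Lambda$ does not depend on $S$.

\subsection{Lifting a symmetry of a finite quotient}

We need the following known result. For free groups the hypothesis on $H_2$ is
empty.

\begin{thm}\label{thm:transitive}
Let $Q$ be a finite group and let $W\in\cL$, with $|\chi(W)|$ sufficiently large
in terms of $Q$. Let $\mu,\mu_0\colon W\to Q$ be epimorphisms which both induce
the zero map $H_2(W;\Z)\to H_2(Q;\Z)$. Then $\mu=\mu_0\circ a$ for some
$a\in\Aut(W)$.
\end{thm}

For surface groups this is a special case of a theorem of Dunfield and Thurston
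\cite[\S6]{DT}, based on work of Livingston \cite{Liv}: for a fixed finite group
$Q$ and sufficiently large genus, two epimorphisms onto $Q$ which send the
fundamental class to the same element of $H_2(Q;\Z)$ differ by a mapping class.

For free groups it is elementary (see \cite{Gil} for much finer statements).
Suppose that the rank $r$ is at least $2|Q|$, and regard an epimorphism as a
generating $r$-tuple of $Q$. After a permutation, the first $|Q|$ entries generate
$Q$. By Nielsen moves we can use them to turn the next $|Q|$ entries into a fixed
list of all the elements of $Q$, and then use this list to turn all the other
entries into $1$. The resulting tuple does not depend on the initial one.

\begin{prop}\label{prop:lift}
Let $Q$ be a finite group and let $\theta\in\Aut(Q)$ with $\theta^2=\mathrm{id}$.
Let $W\in\cL$, with $|\chi(W)|$ sufficiently large in terms of $Q$, and let
$\mu\colon W\to Q$ be an epimorphism which induces the zero map on $H_2$. Then
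there is $\alpha\in\Aut(W)$ of order $2$ such that
$\mu\circ\alpha=\theta\circ\mu$.
\end{prop}

\begin{proof}
Let $L$ be the free group on symbols $a_q,b_q$ with $q\in Q$, and let $\sigma$ be
the automorphism which exchanges $a_q$ and $b_q$ for all $q$. Define
$\nu\colon L\to Q$ by $\nu(a_q)=q$ and $\nu(b_q)=\theta(q)$. Then
$\nu\sigma=\theta\nu$.

We claim that, for $|\chi(W)|$ large, there are $\tau\in\Aut(W)$ of order $2$ and
an epimorphism $\pi\colon W\to L$ with $\pi\tau=\sigma\pi$. If $W$ is free, write
$W=L*L'$, put $\tau=\sigma*\mathrm{id}$, and let $\pi$ kill $L'$. Suppose that $W$
is the fundamental group of a surface of genus $\gamma\ge2|Q|$. This surface is
the double of a compact surface $\Sigma$ of genus $\lfloor\gamma/2\rfloor$ with
one or two boundary circles. We take the base point on $\partial\Sigma$, and we
let $\tau$ be induced by the reflection exchanging the two halves. There is a
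$\pi_1$-surjective map from $\Sigma$ to a wedge of $|Q|$ circles which sends
$\partial\Sigma$ to the base point. Using it on one half with the circles $a_q$,
and on the other half with the circles $b_q$, we obtain $\pi$. This proves the
claim.

The epimorphism $\mu_0=\nu\pi$ satisfies $\mu_0\tau=\theta\mu_0$. It factors
through a free group, so it is zero on $H_2$. By Theorem \ref{thm:transitive} we
have $\mu=\mu_0a$ with $a\in\Aut(W)$. Then $\alpha=a^{-1}\tau a$ has order $2$,
and $\mu\alpha=\mu_0\tau a=\theta\mu_0a=\theta\mu$.
\end{proof}

\subsection{Factorization of an arbitrary element of the kernel}

We can now prove the main result. The proof starts from the subgroups
$\Lambda_{[0,n]}$, as does the tidying procedure of Willis \cite{Willis}.

\begin{thm}\label{thm:factor}
Let $g\in\Comm(\Gamma)$ with $\delta(g)=0$. Then there are an element
$\alpha\in\Comm(\Gamma)$ of order $2$, a finite index subgroup $V\le\Gamma$ and
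$\beta\in\Aut(V)$ such that $g=\alpha\beta$. Consequently
$\ker\delta=\AComm(\Gamma)$, and the three conditions of Theorem \ref{thm:A} are
equivalent.
\end{thm}

\begin{proof}
By \S\ref{sub:class}, an element of order $2$ is an automorphism of a finite index
subgroup of $\Gamma$. So the last sentence follows from the factorization and
\eqref{eq:easy}.

If $g$ normalizes a finite index subgroup $V\le\Gamma$, we take any
$\alpha\in\Aut(V)$ of order $2$ and put $\beta=\alpha g$. Assume from now on that
$g$ normalizes no finite index subgroup of $\Gamma$. Then $g$ has infinite order,
and we fix $\Lambda$ as in Proposition \ref{prop:independent}.

\medskip
\noindent\textbf{Step 1: a pair attached to $g$.}
Put $m=[\Lambda:\Lambda\cap\conj{g}{\Lambda}]$. By \eqref{eq:index}, for all
$a\le b$ we have
\begin{equation}\label{eq:steps}
[\Lambda_{[a,b]}:\Lambda_{[a,b+1]}]\le m,\qquad
[\Lambda_{[a,b]}:\Lambda_{[a-1,b]}]\le m .
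\end{equation}
If $\Lambda_{[0,n]}=\Lambda_{[0,n+1]}$ for some $n$, then
$\Lambda_{[0,n]}\le\conj{g}{\Lambda_{[0,n]}}$, and \eqref{eq:index} shows that $g$
normalizes $\Lambda_{[0,n]}$. This has been excluded. Hence the groups
$\Lambda_{[0,n]}$ decrease strictly, and $|\chi(\Lambda_{[0,n]})|\to\infty$.

For $n\ge6$ put
\[
E_n:=\Lambda_{[1,n]},\qquad U_n:=\Lambda_{[0,n]},\qquad
U'_n:=\conj{g}{U_n}=\Lambda_{[1,n+1]} .
\]
Since $E_n=\conj{g}{\Lambda_{[0,n-1]}}$, we have $|\chi(E_n)|\to\infty$. Both
$U_n$ and $U_n'$ have index at most $m$ in $E_n$. Let $K_n$ be the intersection of
their normal cores in $E_n$, so that $[E_n:K_n]\le(m!)^2$. Because of this bound,
there are a finite group $\overline E$, subgroups $X,Y\le\overline E$ and an
infinite set $I$ of integers $n\ge6$ such that
\[
(E_n/K_n,\ U_n/K_n,\ U'_n/K_n)\cong(\overline E,X,Y)\qquad\text{for all } n\in I .
\]
We fix such isomorphisms. As $K_n$ is normal in both $U_n$ and $U_n'$, we get
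\[
[X]-[Y]=\delta(U_n,U_n')=\delta(g)=0 .
\]

\medskip
\noindent\textbf{Step 2: choice of the finite data.}
By Lemma \ref{lem:triangle}, there are subgroups $A,B,C$ of a finite group $G$
such that $(X,Y)\times\Delta(A,B,C)$ is symmetric. Let $Q_0$ be the ambient group
of the reduction of this pair. Choose $M\ge8$ so large that the alternating group
$S=\Alt(M)$ satisfies the following conditions:
\begin{itemize}
\item[(a)] $M>(m!)^2$;
\item[(b)] $G$ is isomorphic to a proper subgroup of $S$, with which we identify it;
\item[(c)] $2|Q_0|$ divides $[S:A]$.
\end{itemize}
The group $S$ is $2$-generated, so Proposition \ref{prop:independent} provides
$\rho$ and $\Phi$. None of these choices depends on $n$.

Let $n\in I$. Every action of $S$ on fewer than $M$ points is trivial, so $S^6$
has no proper subgroup of index less than $M$. By \eqref{eq:steps} and (a), each
index in the chain
\[
\Lambda_{[1,6]}\ge\Lambda_{[1,7]}\ge\cdots\ge\Lambda_{[1,n]}=E_n\ge K_n
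\]
is less than $M$. Going down the chain, we find that $\Phi(K_n)=S^6$. Therefore
the homomorphism
\[
\Psi\colon E_n\longrightarrow\overline E\times S^6,\qquad
\Psi(u):=(uK_n,\Phi(u)),
\]
is surjective.

\medskip
\noindent\textbf{Step 3: the subgroup $V$.}
Define
\[
V:=\{u\in U_n:\ \rho_1(u)\in A,\ \rho_2(u)\in A,\ \rho_3(u)\in C,\
\rho_4(u)\in B,\ \rho_5(u)\in A\}.
\]
This is a finite index subgroup of $\Gamma$. By \eqref{eq:shift}, the group
$\conj{g}{V}$ is cut out of $U_n'$ by the same conditions imposed on
$\rho_2,\ldots,\rho_6$. In other words,
\begin{align*}
V&=\Psi^{-1}\big(X\times A\times A\times C\times B\times A\times S\big),\\
\conj{g}{V}&=\Psi^{-1}\big(Y\times S\times A\times A\times C\times B\times A\big).
\end{align*}
Comparing the two lines coordinate by coordinate, we obtain
\begin{equation}\label{eq:pair}
\big(\Psi(V),\Psi(\conj{g}{V})\big)=
(X,Y)\times(A,S)\times(A,A)\times(C,A)\times(B,C)\times(A,B)\times(S,A).
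\end{equation}
Up to the order of the factors, this is the product of the three symmetric pairs
\[
(X,Y)\times\Delta(A,B,C),\qquad (A,S)\times(A,S)^*,\qquad (A,A).
\]
So it is symmetric. Let $(Q_1,Q_2)$ be its reduction, with ambient group $Q$, and
choose $\theta\in\Aut(Q)$ with $\theta^2=\mathrm{id}$ and $\theta(Q_1)=Q_2$. Since
$A$ is a proper subgroup of the simple group $S$, we have
\[
Q\cong Q_0\times S\times S .
\]

Let $W\le E_n$ be the preimage under $\Psi$ of the ambient group of
\eqref{eq:pair}. Composing $\Psi$ with the reduction map gives an epimorphism
$\mu\colon W\to Q$, and
\begin{equation}\label{eq:preimages}
V=\mu^{-1}(Q_1),\qquad \conj{g}{V}=\mu^{-1}(Q_2).
\end{equation}

\medskip
\noindent\textbf{Step 4: the map $\mu$ is zero on $H_2$.}
Only the case of surface groups needs an argument. The coordinate $\rho_2$ gives
the factor $(A,A)$ of \eqref{eq:pair}, which is killed by the reduction. So $\mu$
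does not involve this coordinate. Let $W^+\le E_n$ be the group obtained from $W$
by dropping the condition $\rho_2(u)\in A$. Then $\mu$ extends to a homomorphism
$W^+\to Q$, and $[W^+:W]=[S:A]$.

The inclusion of $W$ in $W^+$ induces multiplication by $\pm[S:A]$ on
$H_2\cong\Z$. On the other hand $S$ is perfect and $H_2(S;\Z)\cong\Z/2\Z$, as
$M\ge8$. The K\"unneth formula gives
\[
H_2(Q;\Z)\cong H_2(Q_0;\Z)\oplus(\Z/2\Z)^2,
\]
and this group is annihilated by $2|Q_0|$. By (c), $\mu$ induces the zero map on
$H_2$.

\medskip
\noindent\textbf{Step 5: the involution.}
The group $Q$ does not depend on $n\in I$, whereas
$|\chi(W)|\ge|\chi(E_n)|\to\infty$. So for large $n\in I$, Proposition
\ref{prop:lift} gives $\alpha\in\Aut(W)$ of order $2$ with $\mu\alpha=\theta\mu$.
By \eqref{eq:preimages}, $\alpha$ exchanges $V$ and $\conj{g}{V}$. Regarding
$\alpha$ as an element of $\Comm(\Gamma)$, we conclude that $\beta:=\alpha g$
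normalizes $V$. Thus $\beta\in\Aut(V)$ and $g=\alpha\beta$.
\end{proof}

\section{On the normal subgroups of $\Comm(F)$}

We recall the following result, which is part of \cite[Theorem A]{BELRVW} and
sharpens \cite[Theorem A.2]{Cap}.

\begin{thm}[Barnea--Ershov--Le Boudec--Reid--Vannacci--Weigel]\label{thm:monolith}
The group $\AComm(F)$ is simple, and it is contained in every non-trivial normal
subgroup of $\Comm(F)$.
\end{thm}

\begin{thm}\label{thm:normal}
There is an exact sequence
\[
1\longrightarrow\AComm(F)\longrightarrow\Comm(F)
\overset{\delta}{\longrightarrow}\bigoplus_S\Z\,\varepsilon_S\longrightarrow0,
\]
where $S$ runs over the isomorphism classes of non-abelian finite simple groups.
The simple group $\AComm(F)$ is the commutator subgroup of $\Comm(F)$. The map
$N\mapsto\delta(N)$ is a bijection from the non-trivial normal subgroups of
$\Comm(F)$ to the subgroups of $\bigoplus_S\Z\,\varepsilon_S$.
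\end{thm}

\begin{proof}
The sequence is exact by Lemma \ref{lem:image} and Theorem \ref{thm:factor}. In
particular $\AComm(F)$ contains the commutator subgroup. The latter is a
non-trivial normal subgroup, so the opposite inclusion follows from Theorem
\ref{thm:monolith}. The same theorem shows that every non-trivial normal subgroup
contains $\ker\delta$, which gives the bijection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
By Theorem \ref{thm:normal}, the proper quotients of $\Comm(F)$ are the quotients
of a free abelian group of countably infinite rank. The group $\Comm(F)$ contains
the automorphism group of a free group of rank at least $3$, which is not linear
over any field \cite{FP}. So a finite dimensional representation has non-trivial
kernel, and its image is abelian.
\end{proof}

We return to general $\Gamma$ and record two more consequences of Theorem
\ref{thm:factor}. The second one uses the bound on the number of factors.

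\begin{cor}\label{cor:decide}
Let $g$ be represented by an isomorphism $U\to U'$ between finite index subgroups
of $\Gamma$. Whether $g$ belongs to $\AComm(\Gamma)$ depends only on $U$ and $U'$,
and can be decided from finite generating sets of these subgroups. If $\Gamma$
induces soluble groups on $\Gamma/U$ and $\Gamma/U'$, for instance if the index is
at most $4$, then $g\in\AComm(\Gamma)$.
\end{cor}

\begin{proof}
The right hand side of \eqref{eq:delta} depends only on $U$ and $U'$, and it can
be computed by coset enumeration. In the soluble case it involves only groups of
prime order. Since it lies in $\cZ_0$, it is zero.
\end{proof}

\begin{cor}
A homogeneous quasimorphism $f$ on $\Comm(\Gamma)$ which vanishes on $\Aut(V)$ for
all finite index subgroups $V\le\Gamma$ is a homomorphism.
\end{cor}

\begin{proof}
Let $D$ be the defect of $f$. By Theorem \ref{thm:factor} we have $|f|\le D$ on
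the group $\ker\delta$, so $f$ vanishes there by homogeneity. For any $g,h$ and
$k\ge1$ we have $(gh)^k\in g^kh^k\ker\delta$. Hence
$k\,|f(gh)-f(g)-f(h)|\le2D$ for all $k$.
\end{proof}

\begin{example}
The bound $4$ in Corollary \ref{cor:decide} is sharp. Let $U\le\Gamma$ be a
subgroup of index $5$ such that $\Gamma$ induces $\Alt(5)$ on $\Gamma/U$, and let
$U'$ be a normal subgroup of index $5$. For any isomorphism $U\to U'$, the
coefficient of $[\Alt(5)]$ in \eqref{eq:delta} is $-1$. So no such isomorphism
lies in $\AComm(\Gamma)$.
\end{example}

\begin{example}\label{ex:sharp}
The involution in Theorem \ref{thm:A} cannot be omitted. Let $x,y$ be two members
of a basis of $F$. Let $U$ and $U'$ consist of the elements in which the exponent
sum of $y$, respectively of $x$, is even. Then $x$ belongs to a basis of $U$ and
$x^2$ belongs to a basis of $U'$, so some isomorphism $U\to U'$ sends $x$ to $x^2$.
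The corresponding element $g$ has $\delta(g)=0$. Let $V\le F$ have finite index,
and write $V\cap\langle x\rangle=\langle x^k\rangle$. Then $x^k$ is not a proper
power in $V$, while $gx^kg^{-1}=(x^k)^2$ is. Hence $g\notin\Aut(V)$.
\end{example}

\begin{remark}
Two related problems are not settled here. The first concerns the commensurator of
a cocompact lattice in the automorphism group of a regular tree. It is a subgroup
of $\Comm(F)$, but our argument does not determine its normal subgroups, because
the involution of Proposition \ref{prop:lift} need not be an automorphism of the
tree. The second is whether $\AComm(F)$ is uniformly simple. Theorem \ref{thm:A}
reduces this to bounding the number of conjugates needed to express an
automorphism of a finite index subgroup.
\end{remark}

\end{document}
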